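# Cyclotomic Hecke algebras on Deligne–Lusztig cohomology, and Broué's conjecture for unipotent blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Digne, Michel and Rouquier constructed Hecke algebra actions on the cohomology of the Deligne–Lusztig varieties attached to powers of the half twist. We treat every root of every power of the full twist, in every type, and show that the whole endomorphism algebra of the cohomology is a cyclotomic Hecke algebra. The same method proves Broué's abelian defect group conjecture for unipotent blocks of finite reductive groups at good non-defining primes $\ell\ge5$.

## 1. Introduction

Let $G$ be a connected reductive group over $\overline{\mathbb F}_p$, and $F$ an isogeny some power of which is a Frobenius endomorphism. On the cocharacters of an $F$-stable torus, $F$ acts as $q\phi$, with $q>1$ real and $\phi$ of finite order. Let $W$ be the Weyl group, $\mathrm{Br}^+\subset\mathrm{Br}$ its braid monoid and braid group, and $\boldsymbol\pi=\mathbf w_0^2$ the full twist. Fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.

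Let $k,d\geq1$, put $\theta=2\pi k/d$ and $\zeta=e^{i\theta}$, and let $\mathbf w\in \mathrm{Br}^+$ satisfy
$$(\mathbf wF)^d=\boldsymbol\pi^kF^d. \tag{1}$$
The centralizer $C_{\mathrm{Br}}(\mathbf wF)$ acts on $H^*_c(X(\mathbf w),\overline{\mathbb Q}_\ell)$ by operators $D_b$ [BM], [DMR, §5.2]. The conjectures of Broué, Malle and Michel, stated for $k=1$ in the introduction of [DMR], are:

1. This action factors through a cyclotomic Hecke algebra of $C_W(wF)$.
2. Distinct cohomology groups have no common $G^F$-constituent.

Their purpose is to prove Broué's abelian defect group conjecture for $G^F$.

### Previous results

The main theorems of [DMR, §§5.3–5.4] give the Hecke action for $\mathbf w=\boldsymbol\pi^n$ and $\mathbf w_0\boldsymbol\pi^n$, extending [Lu2] and [BM]. Lusztig settled Coxeter elements [Lu1]. Further cases of the conjectures are in [DM1] and [BDuR].

The strongest general results I know are due to Eteve [Et].

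* He proves disjointness, also integrally, for a suitable $d$-th root of $\boldsymbol\pi$, and computes the dimension of the endomorphism algebra.
* When $F$ acts trivially on $W$, he shows that the $D_b$ span this algebra.
* He extends disjointness to certain parabolic varieties, attached to non-extendable periodic elements. These correspond to minimal $d$-split Levi subgroups.

He leaves the Hecke algebra statement and the application to Broué's conjecture to later work.

Broué's conjecture is known, among other cases, for cyclic defect groups, for principal blocks when $\ell\mid q-1$ [Pu], for $\mathrm{GL}_n(q)$ [CR], and for unipotent blocks of several classical families at linear primes (see [DVV]). When the centralizer of a Sylow subgroup is a torus, Rouquier reduced it to disjointness modulo $\ell$ (see [Du]).

### New results

Let $T$ be an $F$-stable maximal torus of type $w$. The group $\mathcal W=N_{G^F}(T)/T^F\cong C_W(wF)$ is a complex reflection group on the $\zeta$-eigenspace of $\phi$ in $X_*(T)\otimes\mathbb C$. Its braid group $\mathrm{Br}(\mathcal W)$ maps to $C_{\mathrm{Br}}(\mathbf wF)$; see §6.1.

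For a reflecting hyperplane $H$, let $e_H$ be the order of its pointwise stabilizer and $\sigma_H$ a braid reflection around it. Let $L_H\supset T$ be the Levi subgroup whose roots vanish on $H$, and $\nu_H$ its number of positive roots. For a unipotent character $\rho$, let $a_\rho$ and $A_\rho$ be the valuation and the degree of its degree polynomial. Write $\zeta^m=e^{i\theta m}$ for rational $m$.

**Theorem A.** *For every $(G,F)$ and every $\mathbf w$ satisfying (1), the operators $D_b$ induce an isomorphism*
$$\overline{\mathbb Q}_\ell\,\mathrm{Br}(\mathcal W)\Big/\Big(\prod_{j=0}^{e_H-1}\big(\sigma_H-e^{2\pi ij/e_H}(\zeta^{-1}q)^{m_{H,j}}\big)\Big)_H\ \xrightarrow{\ \sim\ }\ \mathrm{End}_{G^F}\Big(\bigoplus_n H^n_c(X(\mathbf w),\overline{\mathbb Q}_\ell)\Big).$$
*The $m_{H,j}$ are, in some order, the numbers $(2\nu_H-a_\rho-A_\rho)/e_H$, where $\rho$ runs over the $e_H$ irreducible constituents of $R_T^{L_H}(1)$. The cohomology groups are pairwise disjoint.*

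Let $\mathcal O$ be a large enough finite extension of the Witt vectors of $\mathbb F=\overline{\mathbb F}_\ell$.

**Theorem B.** *Let $F$ be the Frobenius endomorphism of an $\mathbb F_q$-structure. Let $\ell\geq5$ be different from $p$ and good for $G$; any $\ell\ge7$ is good. Then every unipotent block of $\mathcal OG^F$ with abelian defect groups is derived equivalent to its Brauer correspondent. A tilting complex is given by a direct summand of the cohomology complex of a Deligne–Lusztig variety.*

This includes the principal block whenever the Sylow $\ell$-subgroups are abelian. There is no condition on the centralizer of the defect group.

Both theorems follow from Theorem C in §2, a derived Mackey formula for cuspidal objects on arbitrary $d$-split Levi subgroups. The proofs do not use [Et].

We do not determine the degree in which a given character occurs, and we do not claim that the equivalences are splendid or perverse. We also do not need $\mathrm{Br}(\mathcal W)\to C_{\mathrm{Br}}(\mathbf wF)$ to be bijective, which Bessis proved for roots of $\boldsymbol\pi$ in the split case [Be].

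## 2. Varieties attached to eigenvectors

We identify varieties related by universal homeomorphisms, and we omit Tate twists. The coefficient field $\Lambda$ is $\overline{\mathbb Q}_\ell$ or $\mathbb F$.

### 2.1 Chains

Let $L$ be an $F$-stable Levi subgroup. Let $P_0,\dots,P_r=F(P_0)$ be parabolic subgroups with Levi complement $L$ and unipotent radicals $U_j$. Put
$$Y(P_\bullet)=\{(g_jU_j)_{0\le j\le r}:\ g_{j-1}^{-1}g_j\in U_{j-1}U_j,\ \ g_rU_r=F(g_0)U_r\}.$$
The quotient $X(P_\bullet)=Y(P_\bullet)/L^F$ consists of the sequences of parabolic subgroups $P^0,\dots,P^r=F(P^0)$ with $(P^{j-1},P^j)$ conjugate to $(P_{j-1},P_j)$.

These are ordinary Deligne–Lusztig varieties for $G^r$ with a cyclically twisted isogeny. They are smooth of dimension $\sum_j\dim U_j/(U_{j-1}\cap U_j)$. The group $L^F$ acts freely on $Y(P_\bullet)$, and the stabilizers in $G^F$ are $p$-groups. So the cohomology complex is perfect on both sides.

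We use two standard facts; see [DMR, §2.3], [DM2] and [BDaR].

**(C1)** If $U_{j-1}\cap U_{j+1}\subset U_j$, that is, no wall is crossed twice, then forgetting the $j$-th coordinate is an isomorphism.

**(C2)** If $P'_\bullet$ is a chain of the same length in $L$, then $Y(P'_\bullet U_\bullet)\cong Y(P_\bullet)\times_{L^F}Y^L(P'_\bullet)$.

### 2.2 Eigenvectors and transport

For a real cocharacter $\xi$, let $P(\xi)$ be the parabolic subgroup with roots $\{\alpha:\alpha(\xi)\geq0\}$. Put
$$\Omega_L=\{x\in X_*(Z^\circ(L))\otimes\mathbb C:\ \phi x=\zeta x,\ \ \alpha(x)\ne0\text{ for all roots }\alpha\text{ outside }L\}.$$
If nonempty, this is a connected hyperplane complement. We call its elements *eigenvectors of $G$*. Any solution of $\phi x=\zeta x$ in the complex cocharacter space of an $F$-stable maximal torus lies in $\Omega_{L_x}$, where $L_x$ has the roots vanishing on $x$. Put $\mathcal N=N_{G^F}(L)$. The group $\mathcal W=\mathcal N/L^F$ acts freely on $\Omega_L$.

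Let $x\in\Omega_L$ and $P_t=P(\mathrm{Re}\,e^{it}x)$. Then $P_{t+\theta}=F(P_t)$. Call $t$ *singular* for $x$ if $\mathrm{Re}\,e^{it}\alpha(x)=0$ for some root $\alpha$ outside $L$. At nonsingular times $P_t$ has Levi complement $L$.

A *grid* is a closed discrete set $\mathcal T=\mathcal T+\theta$ of nonsingular times with gaps less than $\pi$. One period of a grid gives a chain, hence varieties $Y_x$ and $X_x$. We write their points as families $(g_tU_t)_{t\in\mathcal T}$ and $(P^t)_{t\in\mathcal T}$ in which translation by $\theta$ acts as $F$. By (C1), they do not depend on the grid.

A grid for $x$ is also a grid for nearby $x'$, with the same $P_t$. So $Y_{x'}=Y_x$, compatibly with refinement of grids. Each homotopy class of paths in $\Omega_L$ therefore gives a $G^F\times L^F$-equivariant isomorphism, which we call *transport*. In particular $m=\dim X_x$ does not depend on $x$.

For $n\in\mathcal N$, right multiplication by $n$ is an isomorphism $Y_{nx}\to Y_x$ over $X_{nx}=X_x$. Let $\widehat{\mathcal N}$ be the group of pairs $(n,\gamma)$, where $\gamma$ is a homotopy class of paths from $x$ to $nx$. It acts on the right on $Y_x$ and commutes with $G^F$. It contains commuting normal subgroups $L^F$ and $\Pi=\pi_1(\Omega_L,x)$, and
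$$\widehat{\mathcal N}/\Pi=\mathcal N,\qquad \widehat{\mathcal N}/L^F=\pi_1(\Omega_L/\mathcal W).$$

If $z$ is an eigenvector of the group $L$ and $\eta>0$ is small, (C2) gives
$$Y_{x+\eta z}\cong Y_x\times_{L^F}Y^L_z. \tag{2}$$
This is compatible with transport in $z$ and with right multiplication by $N_{L^F}(L_z)$.

### 2.3 The functors

For $M\in D^b(\Lambda L^F)$, let $\underline M$ be the associated complex of local systems on $X_x$. Put $R_xM=R\Gamma_c(X_x,\underline M)$, and let ${}^*\!R_x$ be the right adjoint of $R_x$. Call $M$ *cuspidal* if ${}^*\!R^L_zM=0$ for every eigenvector $z$ of $L$ with $L_z\neq L$. On a torus every $M$ is cuspidal.

Let $\Lambda L^F_{\rm un}$ be the sum of the unipotent blocks of $\Lambda L^F$. In characteristic $0$ this is the part belonging to the unipotent characters. Complexes over it are called *unipotent*. By [DL] and [BR, §§9, 11]:

**(U1)** The module $\Lambda L^F_{\rm un}$ lies in the thick subcategory generated by the complexes $R\Gamma_c(X_L(u),\Lambda)$, $u\in W_L$.

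**(U2)** The functors $R_x$ and ${}^*\!R_x$ preserve unipotent complexes.

For (U1) in characteristic $\ell$, note that the generators given in [BR] are the summands of $R\Gamma_c(Y_L(u))$ for the principal block of the finite torus. These are iterated extensions of copies of $R\Gamma_c(X_L(u))$.

**Theorem C.** *Let $x,y\in\Omega_L$, and let $M\in D^b(\Lambda L^F)$ be unipotent and cuspidal.*

*(a) The complex ${}^*\!R_xR_yM$ is an iterated extension of the conjugates $M^n$, $n\in\mathcal W$, each occurring once.*

*(b) If $M$ is a module, then the module ${}^*\!R_xR_yM$ is generated under $\widehat{\mathcal N}$ by one $L^F$-submodule isomorphic to $M$.*

## 3. Proof of Theorem C(a)

We stratify by relative position, as in [DL], [Lu2] and [Et]. The point is that the Wronskian of the two paths $\mathrm{Re}\,e^{it}x$ and $\mathrm{Re}\,e^{it}y$ can only decrease along a stratum that contributes. It is also periodic, so it must be constant.

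Fix an $F$-stable maximal torus and Borel subgroup $T\subset B_L$ of $L$. Let $V=X_*(T)\otimes\mathbb R$. Choose a scalar product on $V$ invariant under $W$ and $\phi$, and extend it to a Hermitian form, linear in the first variable. A chamber $C$ of $V$ corresponds to a Borel subgroup $B_C\supset T$. Write $\mathcal B$ and $\mathcal B_L$ for the flag varieties of $G$ and $L$.

Take a common grid $\mathcal T$ for $x$ and $y$, and put $Q_t=P(\mathrm{Re}\,e^{it}y)=LU'_t$. Let $\mathcal P$ be the projective variety of all families $(P^t)_{t\in\mathcal T}$ with $P^t$ conjugate to $P_t$ and $P^{t+\theta}=F(P^t)$. Let $\iota:X_x\to\mathcal P$ be the inclusion.

Stratify $\mathcal P\times X_y$ by the relative positions of the pairs $(P^t,Q^t)$, $t\in\mathcal T$. For a locally closed union of strata $\Sigma$ and $M'\in D^b(\Lambda L^F)$, put
$$\Theta_\Sigma(M')=R\Gamma\Big(G^F,\ R\Gamma_c\big(\Sigma,\ R\iota_*\underline{M'^\vee}\boxtimes\underline M\big)\Big)[2m].$$
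When $\Sigma$ is the whole space, this is $R\mathrm{Hom}_{G^F}(R_xM',R_yM)$, by Poincaré duality and the Künneth formula.

Write $\Theta_\Sigma=\Theta_\Sigma(\Lambda L^F_{\rm un})$. This is a complex of $L^F$-modules, equal to ${}^*\!R_xR_yM$ for the whole space. For $n\in\mathcal W$, let $\Sigma_n$ be the stratum on which $(P^t,Q^t)$ is conjugate to $({}^nP_t,Q_t)$ for all $t$. These strata are distinct.

**Proposition 3.1.** *Suppose that $x$ and $y$ have no common singular time, and that each gap of $\mathcal T$ contains at most one time singular for $x$ or $y$. Then $\Theta_{\Sigma_n}\cong M^n$, and $\Theta_\Sigma=0$ for every other stratum $\Sigma$.*

The hypotheses can be arranged by rotating $x$ slightly and refining the grid. So the proposition implies Theorem C(a).

### 3.1 The strata $\Sigma_n$

Replacing $x$ by $nx$, we may assume $n=1$. Take a point of $\Sigma_1$ whose first component lies in the closure of $X_x$. We claim that for consecutive $t<t'$ in $\mathcal T$, the quadruple $(P^t,P^{t'},Q^t,Q^{t'})$ is conjugate to $(P_t,P_{t'},Q_t,Q_{t'})$.

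This is clear if the gap contains no singular time. Suppose it contains a time $\tau$ singular for $x$; the case of $y$ is symmetric. Then $Q^t=Q^{t'}$. Moreover $P^t$ and $P^{t'}$ lie in a common conjugate of $P_\tau$, since this is a closed condition that holds on $X_x$.

Conjugate so that $(P^t,Q^t)=(P_t,Q_t)$. Then $P^{t'}={}^gP_{t'}$ with $g\in Q_t$. Both $P_\tau$ and ${}^gP_\tau$ contain $P^{t'}$, so $g\in P_\tau$. Every root of $P_\tau$ is a root of $P_t$ or of $P_{t'}$, whence
$$P_\tau\cap Q_t=(P_t\cap Q_t)(P_{t'}\cap Q_t).$$
The claim follows.

Thus the support of our sheaf in $\Sigma_1$ lies in $X_x\times X_y$. It equals $Y'/L^F$, where $Y'$ is defined like $Y_x$ but with the groups $V_t=U_t\cap U'_t$. The $L^F$-torsor $Y'$ maps equivariantly to both $Y_x$ and $Y_y$. So the sheaf is $\underline{M'^\vee\otimes M}$.

Number one period of the grid from $0$ to $r$. By Lang's theorem, the stack $[G^F\backslash Y']$ is the quotient of the affine space $\prod_{j=1}^r V_{j-1}V_j$ by the connected unipotent group $\prod_{j=0}^{r-1}V_j$. Its dimension is the number of times a root enters $V_t$ during a period.

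Each of the $2m$ wall crossings of the two paths makes exactly one root enter or leave $V_t$. There are as many entries as exits. So the dimension is $m$, and $R\Gamma_c([G^F\backslash Y'])=\Lambda[-2m]$ with trivial $L^F$-action. Hence $\Theta_{\Sigma_1}(M')\cong R\mathrm{Hom}_{L^F}(M',M)$, naturally in $M'$.

### 3.2 Passing to Borel subgroups

Let $\Sigma$ be any other stratum. By (U1), it suffices to prove $\Theta_\Sigma(M')=0$ for $M'=R\Gamma_c(X_L(u))$. From here to the end of §3 we ignore shifts.

For $v\in W$, let $\nabla_v$ be the derived $*$-extension to $\mathcal B\times\mathcal B$ of the constant sheaf on the orbit of relative position $v$. Let $\mathcal B^{(r)}$ be the variety of all sequences $(B^0,\dots,B^r=FB^0)$. Then
$$\bigotimes_j\nabla_{v_j}(B^{j-1},B^j)\ \text{ is the $*$-extension to $\mathcal B^{(r)}$ of the constant sheaf on }X(v_1,\dots,v_r). \tag{3}$$
Indeed, the map $\mathcal B^{(r)}\to[G\backslash(\mathcal B\times\mathcal B)]^r$ is smooth, being covered by a Lang map of $G^r$. So (3) follows from smooth base change and the Künneth formula.

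By (C2), $Y_x\times_{L^F}X_L(u)$ is the variety of a chain of Borel subgroups containing a maximal torus $T_u\subset L$ of type $u$. We build this chain as follows. Fix $t_0\in\mathcal T$, and choose a Borel subgroup $B'\supset T_u$ of $L$ in position $u$ with $FB'$.

* At time $t_0$, follow a minimal gallery from $B'U_{t_0}$ to $(FB')U_{t_0}$.
* Then follow $(FB')U_t$ until time $t_0+\theta$, inserting a minimal gallery at each singular time of $x$.
* Repeat the current Borel subgroup once at each singular time of $y$.

Together with the chain of $y$, this gives pairs $(B_j,Q_j)$, $0\le j\le r$, and times $t_0=\tau_0\le\tau_1\le\dots\le\tau_r\le\tau_{r+1}=t_0+\theta$. Step $j$ takes place at time $\tau_j$ and is of one of two types.

* **An $x$-step.** Here $Q_j=Q_{j-1}$, and $B_{j-1},B_j$ are in position $s_j$, a simple reflection. The root $\alpha$ of $B_{j-1}$ that is not a root of $B_j$ satisfies $e^{i\tau_j}\alpha(x)\in i\mathbb R_{\ge0}$. This number is zero only if $\tau_j=t_0$.
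* **A $y$-step.** Here $B_j=B_{j-1}$, and we put $s_j=1$. The roots $\alpha$ of $Q_{j-1}$ that are not roots of $Q_j$ satisfy $e^{i\tau_j}\alpha(y)\in i\mathbb R_{>0}$.

By (3), $R\iota_*\underline{M'^\vee}$ is the direct image of $\bigotimes_j\nabla_{s_j}$ under the natural proper map $\mathcal B^{(r)}\to\mathcal P$. We may therefore compute $\Theta_\Sigma(M')$ on the preimage of $\Sigma$ in $\mathcal B^{(r)}\times X_y$. Stratify this preimage by the relative positions of the pairs $(B^j,Q^j)$.

The $Q_j$-orbits on $\mathcal B$ are represented by the $B_C$ with $C$ in the dominant cone of $B_L$. So a new stratum is given by such chambers $C_0,\dots,C_r=\phi C_0$. Fix one.

For a chamber $C$, let $x_j^C\in Wx$ be the image of $x$ under an inner automorphism carrying $(T_u,B_j)$ to $(T,B_C)$. Then $x_j^{vC}=vx_j^C$ for $v\in W$. Put $z_j=x_j^{C_j}$. We have
$$\mathrm{Re}\,e^{it}x_j^C\in\overline{C}\quad(\tau_j\le t\le\tau_{j+1}),\qquad z_r=\zeta^{-1}\phi z_0. \tag{4}$$

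### 3.3 Reduction to $L$

Let $O_j\subset\mathcal B$ be the $Q_j$-orbit of $B_{C_j}$, and let $U'_j$ be the unipotent radical of $Q_j$. Put
$$\mathcal Y_j=[U'_j\backslash O_j],\qquad \mathcal Z_j=[(U'_{j-1}\cap U'_j)\backslash(O_{j-1}\times O_j)].$$
Sending $B$ to the image of $B\cap Q_j$ in $L$ makes $\mathcal Y_j$ an $L$-equivariant gerbe over $\mathcal B_L$ with connected unipotent stabilizers. Pullback along it is thus an equivalence of derived categories, inverse to $!$-pushforward up to shift. Let $\mathcal K_j$ be the $!$-pushforward of $\nabla_{s_j}$ from $\mathcal Z_j$ to $\mathcal B_L\times\mathcal B_L$. It is a bounded $L$-equivariant complex.

Pull our stratum back from $X_y$ to $Y_y$. By Lang's theorem, its stack quotient by $G^F$ is the cyclic fibre product of the $\mathcal Z_j$ over the $\mathcal Y_j$, closed up by $F:\mathcal Y_0\to\mathcal Y_r$. Since the stabilizers in $G^F$ are $p$-groups, derived $G^F$-invariants compute the compactly supported cohomology of this quotient. By base change and the Künneth formula, the stratum contributes
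$$R\Gamma(L^F,\Xi\otimes M),\qquad\text{where }\ \Xi=R\Gamma_c\Big(\mathcal B_L^{(r)},\bigotimes_j\mathcal K_j\Big). \tag{5}$$

Assume that this contribution is nonzero. In particular every $\mathcal K_j$ is nonzero. We will show that the stratum lies over some $\Sigma_n$, which is a contradiction.

### 3.4 The Wronskian

Put $\omega(z)=\mathrm{Im}\langle z,y\rangle$. For any root $\alpha$ and any time $\tau$,
$$\omega(s_\alpha z)-\omega(z)\ \text{ is a positive multiple of }\ -\mathrm{Im}\big(e^{i\tau}\alpha(z)\cdot\overline{e^{i\tau}\alpha(y)}\big). \tag{6}$$
We show that $\omega(z_j)\le\omega(z_{j-1})$, and we describe the cases of equality. Write $\tau=\tau_j$.

**The $y$-steps.** Suppose that $\mathcal K_j$ has a nonzero stalk at $(B_L,{}^vB_L)$, with $v\in W_L$. Then some $B$ lies both in the $U'_{j-1}$-orbit of $B_{C_{j-1}}$ and in the $U'_j$-orbit of $B_{vC_j}$.

Take a minimal gallery of Borel subgroups containing $T$, from $B_LU'_{j-1}$ to $B_LU'_j$. Under each of these groups, $B$ lies in the orbit of a unique $B_C$. This gives a sequence of chambers from $C_{j-1}$ to $vC_j$.

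Suppose the gallery loses the root $\alpha$ at some stage. By the Bruhat decomposition in rank one, either $C$ is unchanged, or $\alpha$ is negative on $C$ and $C$ becomes $s_\alpha C$. In the second case
$$\mathrm{Re}\,e^{i\tau}\alpha(x_j^C)\le0\qquad\text{and}\qquad e^{i\tau}\alpha(y)\in i\mathbb R_{>0}.$$
By (6), $\omega(x_j^C)$ does not increase. Since $\tau$ is nonsingular for $x$, it stays constant only if $\alpha(x_j^C)=0$.

As $v$ fixes $y$, we get $\omega(z_j)=\omega(vz_j)\le\omega(z_{j-1})$. Equality forces $vz_j=z_{j-1}$. In that case $\mathrm{Re}\,e^{i\tau}z_j$ and its image under $v$ are both dominant for $L$, by (4), so they are equal. Since $\tau$ is nonsingular for $x$, the vectors $z_j$ and $\mathrm{Re}\,e^{i\tau}z_j$ have the same stabilizer. So in the case of equality, $z_j=z_{j-1}$ and $v$ fixes $z_j$.

**The $x$-steps.** Put $C=C_{j-1}$. Let $\alpha$ be the root, positive on $C$, of its wall of type $s_j$. Then $e^{i\tau}\alpha(z_{j-1})\in i\mathbb R_{\geq0}$. Consider the projective line of Borel subgroups through $B_C$ and $B_{s_\alpha C}$.

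If $\alpha$ is a root of $L$, it is simple for $B_L$. The line lies in $O_{j-1}$ and maps isomorphically onto the corresponding line in $\mathcal B_L$. So $C_j=C$, $z_j=s_\alpha z_{j-1}$ and $\mathcal K_j=\nabla_{s_\alpha}$. Since $\alpha(y)=0$, $\omega$ is unchanged.

If $\alpha$ is not a root of $L$, the line lies in the union of the $U'_j$-orbits of $B_C$ and $B_{s_\alpha C}$. So $\mathcal K_j$ is supported on the diagonal. There are three cases.

* $C_j=s_\alpha C$. Then $z_j=z_{j-1}$.
* $C_j=C$ and $\alpha$ is a root of $U'_j$. Then $z_j=s_\alpha z_{j-1}$ and $\mathrm{Re}\,e^{i\tau}\alpha(y)>0$. By (6), $\omega$ decreases strictly unless $z_j=z_{j-1}$.
* $C_j=C$ and $-\alpha$ is a root of $U'_j$. The line meets $O_j$ in an affine line containing $B_C$. The stalk of $\mathcal K_j$ is $R\Gamma_c(\mathbb A^1,R\jmath_*\Lambda)$, where $\jmath:\mathbb G_m\to\mathbb A^1$ is the inclusion. This is zero, so the case does not occur.

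By (4) and $\phi y=\zeta y$, we have $\omega(z_r)=\omega(z_0)$. So equality holds at every step, and each step is of one of two kinds.

* **Moving.** Here $z_j=s_\alpha z_{j-1}$ and $\mathcal K_j=\nabla_{s_\alpha}$, for a simple root $\alpha$ of $L$ with $e^{i\tau_j}\alpha(z_{j-1})\in i\mathbb R_{>0}$.
* **Resting.** Here $z_j=z_{j-1}$. If $\tau_j$ is singular for $x$, then $\mathcal K_j$ is supported on the diagonal. Otherwise it is supported on the relative positions in the stabilizer of $z_j$ in $W_L$, which is a standard parabolic subgroup.

### 3.5 Using cuspidality

The stabilizers of $L$ on $\mathcal B_L\times\mathcal B_L$ are connected. So each $\mathcal K_j$ is an iterated extension of shifts of complexes $\nabla_v$, with $v$ in the closure of its support. By (3), $\Xi$ is an iterated extension of shifts of complexes $R\Gamma(X_L(v_1,\dots,v_r))$. Here $v_j=s_\alpha$ at moving steps. At resting steps $v_j$ fixes $z_j$, and $v_j=1$ if $\tau_j$ is singular for $x$.

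By (5) and duality, some such sequence satisfies
$$R\mathrm{Hom}_{L^F}\big(R\Gamma_c(X_L(v_1,\dots,v_r)),M\big)\neq0. \tag{7}$$

Put $v=v_1\cdots v_r$. We have $z_0=v_1\cdots v_jz_j$ for all $j$, so $v\phi z_0=\zeta z_0$ by (4). Thus $z_0$ defines an eigenvector $z$ of $L$, on a maximal torus of type $v$. The variety $X_L(v_1,\dots,v_r)$ is that of a chain $D_0,\dots,D_r$ of Borel subgroups of $L$ containing this torus. By (4),
$$D_j\subset L\cap P(\mathrm{Re}\,e^{it}z)\qquad(\tau_j\le t\le\tau_{j+1}).$$

At a singular time $\tau$ of $x$, this chain loses only roots $\beta$ with $e^{i\tau}\beta(z)\in i\mathbb R_{>0}$. So it crosses no wall twice at that time, and by (C1) we may merge those steps into one. After inserting repetitions, the resulting chain lies termwise inside a chain defining $Y^L_z$. By (C2), $R\Gamma_c(X_L(v_1,\dots,v_r))$ is in the image of $R^L_z$.

Since $M$ is cuspidal, (7) forces $W_L$ to fix $z_0$. Then no step is moving, every $z_j$ equals $z_0$, and $\phi z_0=\zeta z_0$. Write $z_0=nx$ with $n\in W$. Comparing stabilizers shows that $n$ normalizes $L$. The equation $\phi z_0=\zeta z_0$ shows that $nW_L$ is $F$-stable. By Lang's theorem, $n$ defines an element of $\mathcal W$, and our stratum lies over $\Sigma_n$. This proves Proposition 3.1. ∎

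## 4. Proof of Theorem C(b)

The argument follows the pattern of the Picard–Lefschetz arguments in [Gr]. Fix $y$ and the module $M$. By part (a), $\Theta(x)={}^*\!R_xR_yM$ is a local system of $L^F$-modules on $\Omega_L$.

**Submodules.** Take any $x$, any common grid, and any locally closed union of strata $\Sigma$. Then $\Theta_\Sigma$ is a module filtered by the $M^n$ with $\Sigma_n\subset\Sigma$. To see this, rotate $x$ slightly without changing the $P_t$ for $t\in\mathcal T$. Then refine the grid, using proper base change, and apply Proposition 3.1.

For an open union of strata $O$, the map $\Theta_O\to\Theta(x)$ is therefore injective. Its image depends only on $I=\{n:\Sigma_n\subset O\}$, as one sees by comparing two choices with their intersection on a common grid. Call such a set $I$ *open at $x$*, and write $\Theta_I$ for the image.

A set open at $x$ is open at nearby points, and $\Theta_I$ is compatible with transport to those points. By Mayer–Vietoris,
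$$\Theta_{I\cup J}=\Theta_I+\Theta_J. \tag{8}$$

**Sublevel sets are open.** Put $h_n(x)=\mathrm{Re}\langle nx,y\rangle$. We claim that for $x'$ near $x$, every set $\{n:h_n(x')\le c\}$ is open at $x$.

Choose a grid containing two times $t$ and $t+\pi/2$. Define a function $g_t$ on strata, with value $\langle v\,\mathrm{Re}\,e^{it}x',\mathrm{Re}\,e^{it}y\rangle$ when $(P^t,Q^t)$ is conjugate to $({}^vP_t,Q_t)$, $v\in W$. For dominant $\xi,\xi'$, the number $\langle v\xi,\xi'\rangle$ decreases weakly as $v$ increases in the Bruhat order. So $g_t$ is upper semicontinuous, and the set $\{g_t+g_{t+\pi/2}\le c\}$ is open. On $\Sigma_n$ this sum equals $h_n(x')$, which proves the claim.

**Moving a value to the bottom.** Choose $x$ generic, so that the $h_n(x)$ are distinct and the real lines $x+\mathbb R\,n^{-1}y$ lie in $\Omega_L$. Fix $n$, and put $x_s=x+s\,n^{-1}y$ for $s\le0$. Identify the modules $\Theta(x_s)$ by transport.

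For $n'\ne n$, the function $h_n(x_s)-h_{n'}(x_s)$ is strictly increasing in $s$, because $\mathcal W$ acts freely and unitarily. For $s$ outside the finite set of zeros of these functions, the sets
$$I_s=\{n':h_{n'}(x_s)<h_n(x_s)\},\qquad J_s=I_s\cup\{n\}$$
are sublevel sets. For $s\ll0$ we have $I_s=\emptyset$. Let $K_n=\Theta_{\{n\}}$ there.

Let $s<s'$ be close to a given $s_0$. Then $I_s,J_s,I_{s'},J_{s'}$ are all open at $x_{s_0}$. Also $I_s\subset I_{s'}$ and $J_{s'}=J_s\cup I_{s'}$. By (8), the equality $\Theta_{J_s}=\Theta_{I_s}+K_n$ therefore propagates from $s\ll0$ to $s=0$. Induction on the value $h_n(x)$ now gives $\Theta(x)=\sum_nK_n$.

Finally, $x_s/|s|$ tends to $-n^{-1}y$ as $s\to-\infty$. So $K_n$ is a transport of $\Theta_{\{n\}}(-n^{-1}y)$. The element $n$ identifies this submodule with $\Theta_{\{1\}}(-y)\cong M$. Hence the $K_n$ are $\widehat{\mathcal N}$-translates of a single copy of $M$. ∎

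For a block idempotent $f$ of $\Lambda L^F$, let $\mathcal N_f$ and $\widehat{\mathcal N}_f$ be its stabilizers, and put $E=\mathcal N_f/L^F$.

**Corollary 4.1.** *Suppose that $\Lambda L^Ff$ is unipotent and cuspidal. Let $\mathcal C=R\Gamma_c(Y_x,\Lambda)f$ and $A=\mathrm{End}_{D^b(\Lambda G^F)}(\mathcal C)^{\rm op}$. Then:*

1. *$\mathrm{Hom}(\mathcal C,\mathcal C[j])=0$ for $j\neq0$.*
2. *As a left $L^F$-module, $A$ is a direct sum of $|E|$ copies of $\Lambda L^Ff$.*
3. *$A$ is spanned by the image of $\widehat{\mathcal N}_f$.*

*Proof.* Take $M=\Lambda L^Ff$ and $y=x$. Then $R\mathrm{Hom}(\mathcal C,\mathcal C)=f\Theta(x)$, so Theorem C(a) gives the first two assertions.

By Theorem C(b), $\Theta(x)$ is generated under $\widehat{\mathcal N}$ by one element $a=fa$. We have $fgf=0$ for $g\notin\widehat{\mathcal N}_f$. So $A=A'a$, where $A'\subset A$ is the span of $\widehat{\mathcal N}_f$. Comparing dimensions gives $A'=A$. ∎

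## 5. Proof of Theorem B

Let $d$ be the order of $q$ modulo $\ell$, and take $k=1$. Let $b$ be a unipotent block with abelian defect groups.

### 5.1 Input from block theory

We use the following results of Cabanes and Enguehard [CE1, in particular Theorem 4.4], [CE2, Chapters 21–22].

**(B1)** The unipotent blocks correspond bijectively to the $G^F$-classes of unipotent $d$-cuspidal pairs $(L,\lambda)$. The block of $(L,\lambda)$ contains the constituents of $R_L^G\lambda$. A Sylow $\ell$-subgroup of $C_G^\circ([L,L])^F$ is a defect group.

**(B2)** Let $Z=Z(L)^F_\ell$, and let $f$ be the block of $L^F$ containing $\lambda$. If $\ell\nmid|Z(G_{\rm sc})^F|$, then $C_G^\circ(Z)=L$ and $C_{G^F}(Z)=L^F$, and $(Z,f)$ is a Brauer pair of the block of $(L,\lambda)$.

Let $(L,\lambda)$ correspond to $b$. The hypothesis of (B2) holds automatically. Otherwise, since $\ell\ge5$, the group $G$ has a factor of type $A_{n-1}(\pm q^a)$ with $\ell$ dividing both $n$ and $q^a\mp1$. That factor has only one unipotent block, so $L$ meets it in a torus. By (B1), a defect group of $b$ then involves a Sylow $\ell$-subgroup of $\mathrm{PSL}_n(\pm q^a)$, which is not abelian.

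By (B1) applied to $L$, the block $f$ has central defect group $Z=Z^\circ(L)^F_\ell$. So $\mathcal OL^Ff\cong\mathrm{Mat}_{\lambda(1)}(\mathcal OZ)$. Its unique simple module $S$ is the reduction of $\lambda$, and $S$ is projective for $L^F/Z$.

Embed $(Z,f)$ in a maximal Brauer pair. Its group is abelian, so it lies in a defect group of $f$ and equals $Z$. Thus $Z$ is a defect group of $b$. It follows that $E=N_{G^F}(Z,f)/C_{G^F}(Z)$ is an $\ell'$-group acting faithfully on $Z$. The Brauer correspondent of $b$ is Morita equivalent to the block algebra $\mathcal O\mathcal N_ff$.

The Levi subgroup $L$ is $d$-split and the roots are rational linear forms, so $\Omega_L\neq\emptyset$. Fix $x\in\Omega_L$, and put
$$\mathcal C=R\Gamma_c(Y_x,\mathcal O)f,\qquad A=\mathrm{End}_{D^b(\mathcal OG^F)}(\mathcal C)^{\rm op}.$$

### 5.2 Cuspidality modulo $\ell$

**Lemma 5.1.** *The module $S$ is cuspidal in the sense of §2.3.*

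*Proof.* Suppose not. Choose an eigenvector $z$ of $L$ with $M={}^*\!R_z^LS\neq0$ and with $L'=L_z$ of minimal dimension. Then $L'\neq L$. The complex $M$ is unipotent by (U2), and cuspidal by (2) and minimality.

The left and right actions of $Z$ on $Y^L_z$ agree and are free. So $Y_z^L/Z$ defines adjoint functors $R_z,{}^*\!R_z$ for the groups $L'^F/Z$ and $L^F/Z$. They preserve perfect complexes and commute with inflation. We work with these quotient groups.

Then $M$ is perfect. Put $\mathcal E=R\mathrm{Hom}(M,M)=R\mathrm{Hom}(R_zM,S)$. Since $S$ is simple and projective, $S\otimes\mathcal E^\vee$ is a direct summand of $R_zM$. So $M\otimes\mathcal E^\vee$ is a direct summand of ${}^*\!R_zR_zM$.

By Theorem C(a) for the group $L$, the cohomology of ${}^*\!R_zR_zM$ lies between the lowest and the highest degree of the cohomology of $M$. Hence $\mathcal E$ is concentrated in degree $0$. As $M\neq0$, the Euler characteristic of $\mathcal E$ is nonzero.

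On the other hand, $M$ lifts to a perfect complex over $\mathcal O[L'^F/Z]$ with virtual character $\chi={}^*\!R_z\lambda$. The Euler characteristic of $\mathcal E$ is $\langle\chi,\chi\rangle$. We show that $\chi=0$.

Since $z$ is not central in $L$, the number $\Phi_d(q)$ divides $|Z^\circ(L')^F/Z^\circ(L)^F|$. So the image of $Z^\circ(L')^F$ in $L'^F/Z$ contains a central element $c$ of order $\ell$. By (U2), $\chi$ is a combination of unipotent characters, so $\chi(cg)=\chi(g)$ for all $g$. Being virtually projective, $\chi$ vanishes on $\ell$-singular elements. One of $g$ and $cg$ is always $\ell$-singular. So $\chi=0$, a contradiction. ∎

The module $\mathbb FL^Ff$ is an iterated extension of copies of $S$, so Corollary 4.1 applies over $\mathbb F$. By Nakayama's lemma:

* $\mathrm{Hom}(\mathcal C,\mathcal C[j])=0$ for $j\ne0$;
* $A$ is $\mathcal O$-free of rank $|E|\,|Z|\,\lambda(1)^2$;
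* $A$ is spanned by the image of the action map $\psi:\widehat{\mathcal N}_f\to A^\times$.

### 5.3 The endomorphism algebra

**Lemma 5.2.** *There is an isomorphism $\mathcal O\mathcal N_ff\cong A$ extending the natural map on $\mathcal OL^Ff$.*

*Proof.* Let $\mathfrak r$ be the radical of $\mathcal OZ$. Since $\widehat{\mathcal N}_f$ spans $A$ and normalizes $Z$, the set $J=\mathfrak rA=A\mathfrak r$ is a topologically nilpotent ideal. By Corollary 4.1, $A_{\mathbb F}=A\otimes\mathbb F$ is free over $\mathbb FZ$. So $\bar A=A/J$ has dimension $|E|\lambda(1)^2$.

*Step 1: $\bar A$ is graded by $E$.* For $v\in E$, let $\bar A_v$ be the span of the images of the elements above $v$. Let $I$ be the augmentation ideal of $\mathbb FZ$. For $c\in Z$, right multiplication by $c-1$ gives a map
$$\bar A\to IA_{\mathbb F}/I^2A_{\mathbb F}=(I/I^2)\otimes\bar A.$$
It sends $a\in\bar A_v$ to $({}^vc-1)\otimes a$. Composing with linear forms on $I/I^2$ gives operators that act by scalars on each $\bar A_v$.

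The $\ell'$-group $E$ acts faithfully on $I/I^2=Z\otimes\mathbb F$. So these scalars separate the elements $v$, and $\bar A=\bigoplus_v\bar A_v$. Each summand contains a unit, so each has dimension $\lambda(1)^2$. Hence $\bar A_1$ is the image $\mathrm{Mat}_{\lambda(1)}(\mathbb F)$ of $\mathcal OL^Ff$.

*Step 2: removing the pure braids.* The group $\Pi$ maps into $\bar A_1$ and centralizes $L^F$. So it acts through a character $\chi_0:\Pi\to\mathbb F^\times$, invariant under conjugation by $\widehat{\mathcal N}_f$. We extend $\chi_0$ to $\widehat{\mathcal N}_f/L^F$.

The group $H_1(\Omega_L,\mathbb Z)$ is free on the meridians of the removed hyperplanes. On the meridians of one $E$-orbit $o$, the character $\chi_0$ has a constant value $c_o$. Let $\Delta_o$ be the product of linear forms defining the hyperplanes in $o$. Then $\Delta_o^{|E|}$ is $E$-invariant, so its winding number along paths is a homomorphism $n_o:\widehat{\mathcal N}_f/L^F\to\mathbb Z$. The character $\prod_o(c_o^{1/|E|})^{n_o}$ extends $\chi_0$.

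Twist $\psi$ by the inverse of the Teichmüller lift of this character. We may then assume $\psi(\Pi)\subset1+J$.

*Step 3: lifting.* This is the usual argument from Puig's theory of source algebras. Let $\Gamma$ be the centralizer of $L^F$ in $1+J$, and put
$$\mathcal G=\{(n,u\,\psi(\hat n)):\ u\in\Gamma,\ \hat n\in\widehat{\mathcal N}_f\text{ above }n\}\subset\mathcal N_f\times A^\times.$$
This group is an extension of $\mathcal N_f$ by $\Gamma$. It contains the graph of $\psi|_{L^F}$ as a normal subgroup, and the quotient is an extension of $E$ by $\Gamma$.

The group $\Gamma$ is complete for the filtration by the $\Gamma\cap(1+J^j)$, whose successive quotients are abelian and killed by $\ell$. As $\ell\nmid|E|$, the extension of $E$ splits. The preimage of a complement is the graph of a homomorphism $\mathcal N_f\to A^\times$. It extends $\psi|_{L^F}$ and agrees with $\psi$ modulo $J$.

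The resulting map $\mathcal O\mathcal N_ff\to A$ is surjective, by Nakayama's lemma over $\mathcal OZ$. The two ranks are equal, so it is bijective. ∎

### 5.4 Generation

We finish with a standard argument for symmetric algebras. Represent $\mathcal C$ by a complex of bimodules that are projective over $\mathcal OG^F$, and let $\mathcal A$ be its opposite dg endomorphism algebra over $\mathcal OG^F$. By truncation, $\mathcal A$ is quasi-isomorphic to $A$, compatibly with the maps from $\mathcal OL^Ff$.

Let $P$ be a perfect complex of $\mathcal OG^F$-modules. By Lemma 5.2, $R\mathrm{Hom}(\mathcal C,P)$ may be viewed as a complex of $\mathcal O\mathcal N_ff$-modules. Its restriction to $L^F$ is perfect. Since $[\mathcal N_f:L^F]$ is prime to $\ell$, it is itself perfect.

So $P'=\mathcal C\otimes^{\mathbb L}_{\mathcal A}R\mathrm{Hom}(\mathcal C,P)$ lies in the thick subcategory $\langle\mathcal C\rangle$ generated by $\mathcal C$. The cone $P''$ of $P'\to P$ satisfies $R\mathrm{Hom}(\mathcal C,P'')=0$. Since $\mathcal OG^F$ is symmetric, $R\mathrm{Hom}(P'',\mathcal C)$ is dual to this complex and also vanishes. Hence $P=P'\oplus P''$.

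The category of perfect complexes is therefore the orthogonal direct sum of $\langle\mathcal C\rangle$ and its orthogonal. Taking $P=\mathcal OG^F$, we see that $\langle\mathcal C\rangle$ consists of the perfect $\mathcal OG^Fb'$-complexes, for some central idempotent $b'$. So $\mathcal C$ is a tilting complex for $\mathcal OG^Fb'$, and Rickard's theorem [Ri] gives
$$D^b(\mathcal OG^Fb')\simeq D^b(\mathcal O\mathcal N_ff).$$

The algebra on the right is a block, so $b'$ is a block. It contains the constituents of the virtual character $R_x\lambda$, which is the nonzero character $R_L^G\lambda$. Indeed, for $d\geq2$ the variety $Y_x$ is an ordinary Deligne–Lusztig variety of $G$, by (C1). For $d=1$, use that Lusztig induction of unipotent characters does not depend on the parabolic subgroup [BMM, Theorem 1.33], applied to $G^r$ as in [DMR, §5.2]. By (B1), $b'=b$. ∎

## 6. Proof of Theorem A

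### 6.1 Roots of $\boldsymbol\pi^k$ and eigenvectors

Order $\mathrm{Br}$ by $a\preccurlyeq b$ if $a^{-1}b\in\mathrm{Br}^+$. It is a lattice. Put $\mu(b)=\mathbf wF(b)$. Then $\mu$ and right multiplication by $\mathbf w_0$ are commuting lattice automorphisms, and $\mu^{j+d}(1)=\mu^j(1)\boldsymbol\pi^k$.

A point of $X(\mathbf w)$ and its translates by powers of $F$ form a gallery along the sequence $(\mu^j(1))_{j\in\mathbb Z}$. Every element of $\mathrm{Br}$ lies between two terms of this sequence. By Deligne's coherence theorem [De], [DMR, §2.2], such a point is therefore the same as a map $\beta:\mathrm{Br}\to\mathcal B$ such that

* $\beta(c)$ and $\beta(c\mathbf s)$ are in position $s$, for all $c$ and all simple reflections $s$;
* $\beta\circ\mu=F\circ\beta$.

The operator $D_b$ of [BM] and [DMR, §5.2] is pullback along $\beta\mapsto\beta(b\,\cdot)$. The same formula identifies the varieties of $F$-conjugate solutions of (1), together with their centralizer actions.

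If $x\in\Omega_T$ for a maximal torus $T$, then $X_x=X(\mathbf w_x)$, where $\mathbf w_x$ is the positive braid of one period of the gallery of $\mathrm{Re}\,e^{it}x$. The next lemma is close to results in [Be], [HN] and [DM2]. We give a proof that covers all our cases.

**Lemma 6.1.** *Every solution $\mathbf w$ of (1) is $F$-conjugate in $\mathrm{Br}$ to some $\mathbf w_x$, with $x\in\Omega_T$ and $T$ of type $w$.*

*Proof.* Work in the real cocharacter space of a maximally split torus. Put
$$c(t)=\sup\{\mu^j(1)\mathbf w_0^{a}:\ j,a\in\mathbb Z,\ j\theta+a\pi\le t\}.$$
This is the supremum of at most $d$ elements. The function $c$ is increasing, and
$$c(t+\pi)=c(t)\mathbf w_0,\qquad c(t+\theta)=\mu(c(t)).$$
In particular $c(t)^{-1}c(t+\theta)$ is $F$-conjugate to $\mathbf w$.

Choose a strictly dominant $\phi$-fixed vector. Let $\xi_t$ be its image under $c(t)$, acting through $W$, and let $C_t$ be the chamber of $\xi_t$. Then $\xi_{t+\theta}=w\phi\,\xi_t$. Over any interval of length $\pi$, the $C_t$ lie on a minimal gallery between opposite chambers. So for each root $\alpha$ there is a $t_\alpha$ such that $\alpha(\xi_t)$ has the sign of $\cos(t-t_\alpha)$ wherever the latter is nonzero.

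Put $x=\int_0^{2\pi}e^{-it}\xi_t\,dt$. Then $w\phi\,x=\zeta x$, and $\mathrm{Re}\,e^{it_\alpha}\alpha(x)>0$ for every $\alpha$. So $x$ is regular. Let $C'_t$ be the chamber of $\mathrm{Re}\,e^{i(t+\pi/2)}x$. The inequality says that $C'_t$ makes each wall crossing earlier than $C_t$ does, by a time in $(0,\pi)$.

Hence, for close generic times $t<t'$, neither of the sequences $C_t,C_{t'},C'_{t'}$ and $C_t,C'_t,C'_{t'}$ crosses a wall twice. So they define the same positive braid. Let $b_t$ be the reduced lift of the relative position of $(C_t,C'_t)$. Multiplying these relations over a period gives
$$c(t)^{-1}c(t+\theta)\,F(b_t)=b_t\,\mathbf w_x.\qquad ∎$$

We may therefore assume that $X(\mathbf w)=X_x$, with $0$ nonsingular for $x$. By Springer's theory [Sp], [BM], $\mathcal W$ is a reflection group and $\Omega_T$ is the complement of its reflecting hyperplanes. The inclusion of $\Omega_T$ in the set of $W$-regular vectors induces the homomorphism $\mathrm{Br}(\mathcal W)=\pi_1(\Omega_T/\mathcal W)\to C_{\mathrm{Br}}(\mathbf wF)$.

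Transport agrees with the operators $D_b$. Indeed, let $\gamma$ be a path in $\Omega_T$ from $x$ to $x'$. Let $c(\gamma,t)$ be the braid of $\gamma$ followed by the arc from $x'$ to $e^{it}x'$. For nonsingular $t$, this braid is locally constant in the endpoint. So transport sends $\beta$ to $(\beta(c(\gamma,t)))_t$. If $x'=nx$ and $\gamma$ has braid $b$, then $c(\gamma,t)=b\,c(1,t)$, as required.

### 6.2 The Hecke relations

Apply Corollary 4.1 with $\Lambda=\overline{\mathbb Q}_\ell$, $L=T$, and $f$ the idempotent of the trivial character. It shows that the cohomology groups of $X_x$ are disjoint. It also shows that their endomorphism algebra has dimension $|\mathcal W|$ and is a quotient of $\overline{\mathbb Q}_\ell\mathrm{Br}(\mathcal W)$.

We reduce to rank one, as in [DMR, §5.3]. Let $H$ be a reflecting hyperplane, $x_0$ a generic point of $H$, and $z\neq0$ a vector of the eigenspace orthogonal to $H$. Then $L_{x_0}=L_H$. The braid reflection $\sigma_H$ is conjugate to the path $x_0+\eta e^{i\tau}z$, $0\le\tau\le2\pi/e_H$. By (2), it acts on
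$$X_{x_0+\eta z}=Y_{x_0}\times_{L_H^F}X^{L_H}_z$$
as $1\times\sigma$. Here $\sigma$ is the time translation $(B^t)\mapsto(B^{t+2\pi/e_H})$.

For the group $L_H$, the relative Weyl group is cyclic of order $e_H$, and its braid group is generated by $\sigma$. By Corollary 4.1, $\mathrm{End}_{L_H^F}H_c^*(X^{L_H}_z)$ has dimension $e_H$ and is generated by $\sigma$. So this cohomology is a sum of $e_H$ distinct irreducible characters $\rho$, each occurring once, and $\sigma$ acts on them by distinct scalars $u_\rho$.

By the Künneth formula, $\prod_\rho(\sigma_H-u_\rho)$ acts as zero on $H^*_c(X_x)$. The quotient of $\overline{\mathbb Q}_\ell\mathrm{Br}(\mathcal W)$ by these relations has dimension at most $|\mathcal W|$. This is the Broué–Malle–Rouquier freeness theorem in characteristic zero; see [Eti]. So the quotient maps isomorphically onto the endomorphism algebra.

### 6.3 The parameters

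It remains to find the $u_\rho$. Replace $G$ by $L_H$, and write $X=X_z$, $h=e_H$ and $\nu=\nu_H$. Put
$$m_\rho=(2\nu-a_\rho-A_\rho)/h,\qquad \varepsilon_\rho=\langle\rho,R_T^G(1)\rangle=\pm1.$$
Choose $\delta$ such that $\phi^\delta=1$ on $X_*(T)\otimes\mathbb R$ and $F^\delta$ is a Frobenius endomorphism. Take a grid that is also stable under translation by $2\pi/h$. Then $\sigma$ is a finite endomorphism of $X$, it commutes with $F^\delta$, and $\sigma^{\delta kh}=F^{\delta d}$.

**Absolute values.** We use two facts from [DMR, §3.3]. First, each eigenvalue of $F^\delta$ on the $\rho$-part of the cohomology is a root of unity times some $q^{\delta j}$. Second, the alternating sum of the corresponding monomials $t^j$ is
$$\sum_\chi\langle\rho,R_{\tilde\chi}\rangle\,\tilde\chi_t(T_{\mathbf w_z}F),$$
where $\tilde\chi_t$ are the characters of the extended Iwahori–Hecke algebra with parameter $t$.

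In each representation occurring in this sum, $T_{\boldsymbol\pi}$ acts by $t^{hm_\rho}$. By (1), the sum is a multiple of $t^{khm_\rho/d}$. Since $\rho$ occurs only once in the cohomology,
$$u_\rho=\omega_\rho q^{m_\rho}\qquad\text{with }\omega_\rho\text{ a root of unity.}$$
We must show that the numbers $\omega_\rho\zeta^{m_\rho}$ are exactly the $h$-th roots of unity.

**Traces.** For all $j\geq1$,
$$\sum_\rho\varepsilon_\rho\,\rho(1)\,u_\rho^j=|X^{\sigma^j}|. \tag{9}$$
For large $j$ this is Fujiwara's theorem [Fu], [DMR, §2.2]. For general $j$, let $n$ be a large prime that splits completely in the field generated by the $u_\rho$. Modulo a prime above $n$, each side of (9) is unchanged when $j$ is replaced by $jn$. So (9) holds modulo infinitely many primes, and hence exactly.

For $0<j<h$, the set $X^{\sigma^j}$ is empty. Indeed, put $\tau=2\pi j/h<2\pi$ and suppose $B^{t+\tau}=B^t$. Then the relative positions of $(B^t,B^{t+\tau/2})$ and $(B^{t+\tau/2},B^{t+\tau})$ are inverse to each other. As $\tau/2<\pi$, these are the positions of the corresponding pairs of groups $P_t$, so $P_{t+\tau}=P_t$. This is false, because $e^{i\tau}z$ is the image of $z$ under a nontrivial element of $W$.

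**Degrees.** Let $D_\rho$ be the degree polynomial of $\rho$. We claim that $D_\rho(\zeta)=\varepsilon_\rho$; compare [BMM]. We have
$$D_\rho=|W|^{-1}\sum_{v\in W}\langle\rho,R_{T_v}^G(1)\rangle\deg R_{T_v}^G(1).$$
By [Sp], the polynomial $\deg R^G_{T_v}(1)$ vanishes at $\zeta$ unless the $\zeta$-eigenspace of $T_v$ has maximal dimension, that is, unless $T_v$ is conjugate to $T$. So $D_\rho(\zeta)/\varepsilon_\rho$ does not depend on $\rho$. It equals $1$ for the trivial character.

**Varying $q$.** Let $n\equiv1\pmod\delta$ be a prime. Everything above applies to $(F^n,n\theta)$, with the same $T$, $z$, $\phi$ and $\zeta$. The data $\varepsilon_\rho$, $D_\rho$ and $m_\rho$ do not change [Lu3]. We obtain a variety $X^{(n)}$ and eigenvalues $\omega^{(n)}_\rho q^{nm_\rho}$.

By (9), these $h$ eigenvalues form a Galois-stable set. So the roots of unity $\omega^{(n)}_\rho$ have bounded degree, and lie in a finite set independent of $n$. Take a number field containing this set, the $\omega_\rho$, the number $q^{1/h}$, the $\delta$-th roots of unity and the coefficients of the $D_\rho$. Among the primes that split completely in it, infinitely many give the same tuple $(\omega^{(n)}_\rho)=(\omega'_\rho)$. We keep only these $n$.

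The permutation $(B^t)\mapsto(F^{-1}B^{t+\theta})$ of $X^{(n)}$ has order dividing $n$. It commutes with $\sigma$, and its fixed set is $X$. Hence
$$|(X^{(n)})^{\sigma^j}|\equiv|X^{\sigma^j}|\pmod n.$$
Also $q^{n/h}\equiv q^{1/h}$ modulo primes above $n$. Applying (9) and letting $n$ vary, we get
$$\sum_\rho\varepsilon_\rho\rho(1)(\omega'_\rho q^{m_\rho})^j=\sum_\rho\varepsilon_\rho\rho(1)(\omega_\rho q^{m_\rho})^j\qquad(j\geq1).$$
The right side involves $h$ distinct exponentials with nonzero coefficients. So the pairs $(\omega'_\rho,m_\rho)$ are a permutation of the pairs $(\omega_\rho,m_\rho)$.

For $0<j<h$, consider the polynomial in $t$
$$\sum_\rho\varepsilon_\rho D_\rho(t^h)\,\big(\omega'_\rho t^{hm_\rho}\big)^j.$$
By (9), it vanishes at the infinitely many points $t=q^{n/h}$, so it is zero. Evaluating at $t=e^{i\theta/h}$ gives
$$\sum_\rho(\omega_\rho\zeta^{m_\rho})^j=0\qquad(0<j<h).$$
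By Newton's identities, the $h$ numbers $\omega_\rho\zeta^{m_\rho}$ are the roots of $t^h-c$ for some constant $c$.

The trivial character has the strictly largest exponent, $2\nu/h$. As (9) is nonnegative for all $j$, its root of unity is $1$. So $c=\zeta^{2\nu}$. This equals $1$, because $\dim X=\nu\theta/\pi$ is an integer.

Thus $u_\rho=(\omega_\rho\zeta^{m_\rho})\,(\zeta^{-1}q)^{m_\rho}$, and the first factor runs over the $h$-th roots of unity. This proves Theorem A. ∎
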